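# A relativistic free field in the Néel phase of the quantum Heisenberg antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the spin-$S$ Heisenberg antiferromagnet on $\mathbb Z^d$, $d\ge2$, at zero temperature. We prove that whenever it has Néel order, the transverse staggered spin field converges at large scales to a massless relativistic free field. The long-wavelength dynamical structure factor concentrates on a single cone $E=c_s|k|$, with the weight predicted by effective field theory. There is no small parameter: the result covers $S=1/2$ in three dimensions and every $S\ge1$ in two. The proof rests on an exact random-walk representation inside the loop path integral.

## 1. Introduction

Bodmann, Leschke and Warzel [1] constructed a rigorous path integral for a quantum spin. They closed by naming two uses for such integrals: understanding the saddle-point approximation, and deriving the effective field theories of quantum lattice magnets. The basic example is the prediction, going back to Anderson [2], that an ordered antiferromagnet is described at low energy by free massless bosons with a sharp velocity. We prove this for the transverse spin field, using the loop form of the path integral.

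### 1.1 The result

Let $d\ge2$, $D=d+1$ and $S\in\{\frac12,1,\dots\}$. On the torus $(\mathbb Z/L\mathbb Z)^d$, $L$ even, put $\mathbf n_x=(-1)^{x_1+\dots+x_d}\mathbf S_x$ and
$$H=\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y-h\sum_xn^3_x,\qquad 0<h\le1 .$$
There is a unique ground state $\Omega$, with energy $E_0$. Let $e(h)=\lim E_0/L^d$. The spontaneous magnetization is $m=\lim_{h\downarrow0}(e(0)-e(h))/h$.

For $\alpha=1$ or $3$, the off-diagonal entries of $H$ are nonpositive in a joint eigenbasis of the $n_x^\alpha$. Hence the Euclidean correlation functions
$$\langle\Omega,\,n^\alpha_{x_1}e^{-(t_2-t_1)(H-E_0)}n^\alpha_{x_2}\cdots n^\alpha_{x_r}\Omega\rangle,\qquad t_1\le\dots\le t_r,$$
are the moments of a process $\sigma^\alpha_x(t)$, stationary in $x$ and $t$. A *Néel state* is any subsequential limit, taking first $L\to\infty$ and then $h\downarrow0$.

Its dynamical structure factor $\mathcal S$ and its rescaled transverse field are defined by
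$$\mathbb E\,\sigma^1_0(0)\sigma^1_x(t)=\int e^{ik\cdot x-|t|E}\,\mathcal S(dk,dE),\qquad 
\phi_\ell(f)=\ell^{-\frac{D+2}2}\sum_x\int f\big(\tfrac x\ell,\tfrac t\ell\big)\sigma_x^1(t)\,dt .$$

**Theorem.** *Suppose $m>0$. For every Néel state there are constants $\rho,\chi>0$ such that the following hold, with $c_s=\sqrt{\rho/\chi}$.*

*(a) For every real $f\in C_c^\infty(\mathbb R^D)$, as $\ell\to\infty$, $\phi_\ell(f)$ converges in law and in all moments to a centred Gaussian of variance*
$$\int\frac{m^2\,|\hat f(k,\omega)|^2}{\rho|k|^2+\chi\omega^2}\,\frac{dk\,d\omega}{(2\pi)^D}.$$

*(b) For every bounded continuous $F(k,E)$ that vanishes for large $|k|$,*
$$\lim_{\ell\to\infty}\ell^{d-1}\int F(\ell k,\ell E)\,\mathcal S(dk,dE)=\frac{m^2}{2\sqrt{\rho\chi}}\int\frac{F(k,c_s|k|)}{|k|}\,\frac{dk}{(2\pi)^d}.$$

*(c) The constants satisfy $m^2\le\rho\le S(S+1)$ and $\dfrac{m^2}{4dS(S+1)}\le\chi\le\dfrac1{4d}$.*

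The hypothesis $m>0$ holds for all $(d,S)\ne(2,\frac12)$ [3–6]. A bootstrap proof of order in the remaining case has recently been announced [7]. The works [4–6] also give $m=S-O(1)$. So (c) yields $c_s=2\sqrt d\,S+O(1)$, which confirms the saddle-point velocity at large spin.

By rotation symmetry the theorem applies to any one transverse direction. I do not treat higher correlations mixing the two transverse directions. The constants $\rho,\chi$ are defined by the limit, and I do not prove uniqueness of the Néel state or a rate of convergence.

### 1.2 Previous results

The best results I know for this model are bounds with non-matching constants. Infrared bounds and sum rules fix the order of magnitude of the transverse correlations [3–5, 8]. Koma [9] constructed excitations with $v_{\min}|k|\le\Delta E\le v_{\max}|k|$. These results allow a continuum of velocities. They give neither the existence of a scaling limit nor its Gaussianity.

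Exact results are known for other models:

- the spin-wave asymptotics of two-point functions in the classical abelian Villain model at sufficiently low temperature [10];
- the free-field limit of the integrable six-vertex model [11];
- the low-temperature free energy of the ferromagnet [12, 13].

### 1.3 Method and credits

We start from the Aizenman–Nachtergaele loop representation [14]. An $SU(2)$ identity lets us insert *hubs*, where strands are reconnected uniformly. Given the closed loops, the connection probabilities of the other strands are governed by the Green function of a Markov chain (§3). We control the geometry of this chain (§4), show that no single strand matters (§5), deduce Gaussianity (§6), and homogenize the chain (§7).

Deriving a free field by homogenization goes back to Naddaf and Spencer [15]. Lemma 6 is a relative of the BEST theorem on Eulerian tours. Section 4 adapts arguments of Ráth [16] and Benjamini–Tassion [17]. Section 7 uses stream tensors as in [18], the truncation method of Oelschläger and Zhikov, and the two-scale convergence of Bourgeat, Mikelić and Wright. As I recall it, conditioning on unpinned cycles also appears in a 2026 OpenAI preprint on the ferromagnet. I have not been able to check that text and use no result from it.

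## 2. Estimates for the spin system

Constants $C,c>0$ may change from line to line. We use Gaussian domination [3, 5]: for $\alpha\in\{1,3\}$ and real $a_{xy}$,
$$H-\sum_{\langle xy\rangle}a_{xy}(n^\alpha_x-n^\alpha_y)\ \ge\ E_0-\tfrac12\sum_{\langle xy\rangle}a_{xy}^2. \tag{1}$$
The staggered field preserves the reflection positivity behind (1).

**Lemma 1.** *Let $\lambda=2\sum_i(1-\cos k_i)$ and $\kappa=S(S+1)$. In a Néel state, $\sigma^1$ has a spectral density $g$ satisfying*
$$\frac{m^2}{\kappa\lambda+\omega^2/(4d-\lambda)}\le g(k,\omega)\le\frac1{\lambda+\omega^2/(4d\kappa)}. \tag{2}$$
*The averages of $\sigma^1$ and $\sigma^3$ over large space-time cubes converge in probability to $0$ and $m$.*

*Proof.* Put $A=L^{-d/2}\sum e^{ik\cdot x}n^1_x$, and let $\mu_k$ be the spectral measure of $H-E_0$ in $A\Omega$. The finite-volume density is $g_L=\int2E(E^2+\omega^2)^{-1}d\mu_k$. The second-order expansion of (1), and the double commutator $[A^*,[H,A]]$, give
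$$2\int E^{-1}d\mu_k\le1/\lambda,\qquad 2\int E\,d\mu_k\le\kappa(4d-\lambda)+hS .$$
Apply Jensen's inequality to the measure $2E\,d\mu_k$ and the concave function $s/(1+\omega^2s)$ of $s=E^{-2}$. This gives the upper bound, which is integrable because $d\ge2$.

At $k=0$, rotating the field gives $2\int E^{-1}d\mu_0=m_L/h$, where $m_L=\langle n^3_x\rangle$. So this mode disappears as $L\to\infty$. By concavity of $E_0$ in $h$, $m_L\to m$ in the iterated limit.

Let $B=L^{-d/2}\sum e^{ik\cdot x}S^2_x$. By symmetry its spectral measure is $\mu_{k+(\pi,\dots,\pi)}$, and $|\langle[B^*,A]\rangle|=m_L$. Hence
$$m_L^2\le4|\langle B\Omega,A\Omega\rangle|^2\le g_L\cdot2\int(E+\omega^2/E)\,d\mu_{k+(\pi,\dots,\pi)},$$
which gives the lower bound. The claim about averages of $\sigma^1$ follows from (2).

The Feynman–Kac formula, after cutting the bonds around $[1,n]^d$, gives in the limit
$$\mathbb E\exp\Big(\epsilon\int_0^n\sum_{x\in[1,n]^d}\sigma^3_x\,dt\Big)\le\exp\big(n^D[e(0)-e(\epsilon)]+Cn^d\big).$$
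So the ergodic average of $\sigma^3$ is almost surely at most $m$. Its mean is $m$, so it equals $m$. ∎

In finite volume $\sigma^\alpha$ is a jump process. A jump changes both ends of a bond by the same amount $\pm1$, or, if $\alpha=1$, one site by $\pm1$. Let $K_e$ be the signed count of jumps at the bond or site $e$.

**Lemma 2.** *For piecewise continuous, compactly supported $a,b$ with $|b|\le1$, the variable*
$$W=\int\sum a_{xy}(t)(\sigma^\alpha_x-\sigma_y^\alpha)\,dt+\int\sum b_e(t)\,dK_e$$
*satisfies $\mathbb Ee^W\le\exp(C\|a\|_2^2+C\|b\|_2^2)$.*

*Proof.* We have $\mathbb Ee^W=\langle\Omega,\mathcal T\exp(-\int(H_t-E_0)dt)\,\Omega\rangle$, where $\mathcal T$ denotes time ordering. Here $H_t$ is the left side of (1) with its off-diagonal entries multiplied by $e^{\pm b_e(t)}$. In the Hermitian part these factors become $\cosh b_e(t)$. By (1), that part is at least $E_0-C\sum a_{xy}^2-C\sum b_e^2$. This bounds the norm of the evolution. ∎

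By scaling, $\|W\|_r\le C_r(\|a\|_2+\|b\|_2+\|b\|_\infty)$ for every $r<\infty$. Since $d\sigma_x=\sum_{e\ni x}dK_e$, this covers integrals against $d\sigma_x$. In particular it controls the replacement of Riemann sums by integrals, through
$$\tau\sigma_x(t)-\int_t^{t+\tau}\sigma_x(s)\,ds=-\int_t^{t+\tau}(t+\tau-s)\,d\sigma_x(s). \tag{3}$$

**Lemma 3.** *Let $q_1,\dots,q_k$ be spatial cubes of side $R$ at times $t_i$, with space-time centres $y_i$. Put*
$$M^\alpha=\sum_iR^{-d}\sum_{x\in q_i}\sigma_x^\alpha(t_i),\qquad\vartheta=\max_i\sum_j(R+|y_i-y_j|)^{-1}.$$
*In a Néel state, with $c$ independent of $R$,*
$$\mathbb P(M^3\le km/2)+\mathbb P(|M^1|\ge km/2)\le3e^{-ck/\vartheta}.$$

*Proof.* Spread the uniform probability measure on $q_i\times\{t_i\}$ successively over concentric space-time cubes of sides $R,2R,\dots,2^nR$. This is done by a flow $F_i$ on $\mathbb Z^d\times\mathbb R$ with $|F_i(y)|\le C(R+|y-y_i|)^{-d}$. Since $d\ge2$,
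$$\int|F_i||F_j|\le C(R+|y_i-y_j|)^{-1}.$$
Thus $M^\alpha$, minus $k$ averages over large cubes, is a variable $W$ with $\|a\|_2^2+\|b\|_2^2\le Ck\vartheta$ and $\|b\|_\infty\le C\vartheta$. Apply Lemma 2 to $\pm c'W/\vartheta$, with $c'$ small, and use Markov's inequality. Pass to the Néel state, let $n\to\infty$, and use Lemma 1. ∎

Now write each spin as a sum of $2S$ spins $\frac12$, called *lines*. Rotate the lines at odd sites by $\pi$ about axis 2. Then $n_x^\alpha=\sum_{a\text{ at }x}s^\alpha_a$ for $\alpha=1,3$, and up to a constant
$$-H=\tfrac12\sum_{\langle ab\rangle}Q_{ab}+h\sum_a|{\uparrow}\rangle\langle{\uparrow}|_a,\qquad Q=\big(|{\uparrow\uparrow}\rangle+|{\downarrow\downarrow}\rangle\big)\big(\langle{\uparrow\uparrow}|+\langle{\downarrow\downarrow}|\big). \tag{4}$$
By Perron–Frobenius in the $s^1$ basis, the ground state on this larger space is unique and overlaps the all-up vector. It is symmetric in the lines at each site, so it is $\Omega$.

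The next lemma combines the Lee–Yang theorem of Asano and Suzuki–Fisher with Newman's inequality [19].

**Lemma 4.** *If $U=\sum_ic_i\sigma^1_{x_i}(t_i)$ with all $c_i\ge0$, then $\mathbb EU^{2r}\le(2r-1)!!\,(\mathbb EU^2)^r$.*

*Proof.* Use the coherent representation: a basis vector is the product of the variables $z_a$ over its down spins. Call a polynomial *stable* if it does not vanish when all variables have positive real part. By [20, §3], an invertible operator $T$ preserves stability if its symbol $T[\prod_a(1+z_aw_a)]$ is stable.

The symbols of $e^{t|\uparrow\rangle\langle\uparrow|}$ and $e^{2\zeta s^1}$ are
$$e^t+zw\qquad\text{and}\qquad\tfrac12\big[e^\zeta(1+z)(1+w)+e^{-\zeta}(1-z)(1-w)\big].$$
They are stable for real $t$ and $\operatorname{Re}\zeta\ge0$. The symbol of $1+tQ$, $t>0$, is
$$(1+z_1w_1)(1+z_2w_2)+t(1+z_1z_2)(1+w_1w_2).$$
It vanishes only if $M(z_1)=-tM(w_2)$, where $M(z)=(1+zw_1)/(1+zz_2)$. This is impossible, because $M$ maps the right half-plane into a disc not containing $0$.

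Obtain $\Omega$ by applying $e^{-tH}$, $t\to\infty$, to the all-up vector, which is the polynomial $1$. Pairing with that vector is evaluation at $z=0$. Trotter's formula and Hurwitz's theorem now show that $\mathbb Ee^{\zeta U}\ne0$ for $\operatorname{Re}\zeta>0$. This even function of exponential type therefore equals $\prod_j(1+a_j\zeta^2)$ with $a_j>0$. Compare its coefficients with those of $\exp(\zeta^2\sum a_j)$. ∎

## 3. Strands, hubs and a random walk

### 3.1 The loop representation

Expand $\operatorname{Tr}e^{-\beta H}$ using (4), as in [14]. On the time circle, put Poisson *links* of rate $\frac12$ between neighbouring lines and Poisson *pins* of rate $h$ on each line. Orient even lines upwards and odd lines downwards. At a link, a curve crosses to the other line and follows its orientation.

Cutting the resulting loops at the pins gives *strands*. A strand is *closed* if it is a loop without pins, and *open* otherwise. The Poisson measure is weighted by $2^{\#\text{closed strands}}$. The spin processes are obtained by summing colours over the lines at a site:

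- for $\sigma^1$, all strands get independent fair colours $\pm\frac12$;
- for $\sigma^3$, closed strands get such colours and open strands get $+\frac12$.

Fix an even integer $R$, to be chosen in §4, and put $\tau=R^{-d}$. Tile space-time by the *bricks*
$$\big(2Rz+jR(1,\dots,1)+[0,2R)^d\big)\times[j\tau,(j+1)\tau],\qquad z\in\mathbb Z^d,\ j\in\mathbb Z .$$
The top and the bottom of a brick each consist of $2^d$ *faces*. A face is a cube of side $R$ shared with one other brick.

A *port* is a point of a line at a time in $\tau\mathbb Z$. It leaves one brick and enters another. A brick is *sealed* if it has no pin and no link to another brick.

A *matching* $\pi$ of a brick is a bijection from its entering ports to its leaving ports. It defines an operator $T_\pi$ from bottom to top, with entry $1$ if all matched ports carry equal spins and $0$ otherwise.

**Lemma 5.** *On the lines of a brick, $\exp(\frac\tau2\sum Q_{ab})=\sum_\pi\mu(\pi)T_\pi$ with all $\mu(\pi)>0$.*

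*Proof.* Call $\pi$ *accessible* if, for every $\tau>0$, it has positive weight in some nonnegative expansion of this operator. A product of operators $T_\pi$ is a positive multiple of another. So, by the semigroup property, accessible matchings are closed under composition.

The Taylor series shows that $1$ and all products of the $Q_{ab}$ are accessible. If $a,a'$ have a common neighbour $b$, then
$$1+Q_{ab}Q_{a'b}+Q_{a'b}Q_{ab}=Q_{ab}+Q_{a'b}+\mathrm{Swap}_{aa'} .$$
Indeed, before the rotation $Q=1-\mathrm{Swap}$, and the identity says that the antisymmetrizer on $(\mathbb C^2)^{\otimes3}$ vanishes. So these swaps are accessible.

They generate all permutations of the even lines and of the odd lines. Together with the $Q_{ab}$ they generate all matchings. Finally, average the expansions obtained for the different $\pi$. ∎

Replace the links inside each sealed brick by a matching with weight $\mu(\pi)$, keeping the Poisson normalization factor. This is an operator identity. It therefore preserves the joint law of the pins, the links between bricks, and the colours at ports and at those links.

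Adding a link or pin to the original model at most doubles its weight. Hence the pins and the links between bricks have factorial moments bounded by those of Poisson processes with doubled rates.

Given the configuration, declare each sealed brick a *hub*, independently, with probability $\min\mu/\mu(\pi)\ge p_0>0$. Then, given the set of hubs and everything outside them, the matchings in the hubs have law proportional to $2^{\#\text{closed strands}}$.

### 3.2 The random-walk identity

Consider a finite directed multigraph with a distinguished vertex $\partial$. At every other vertex, suppose the in-degree equals the out-degree. A *routing* chooses a bijection from in-edges to out-edges at each such vertex. It splits the edges into trails from $\partial$ to $\partial$ and *circuits*. Write $e\to e'$ if $e'$ is $e$ or an iterated successor of $e$.

Let $P$ be the walk on edges that leaves the head of its current edge by a uniform out-edge, and is killed at $\partial$.

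**Lemma 6.** *Suppose the number $\mathcal N$ of circuit-free routings is positive. Let $\mathcal N(e,e')$ count the routings in which $e\to e'$ and every circuit contains $e'$. Then*
$$\mathcal N(e,e')/\mathcal N=(1-P)^{-1}(e,e').$$

*Proof.* Every edge leads to $\partial$, so $1-P$ is invertible. If $e$ ends at $\partial$, then $\mathcal N(e,e')=\delta_{ee'}\mathcal N$. Otherwise let $e$ end at a vertex $v$ of in-degree $k$. We must show
$$\mathcal N(e,e')-\delta_{ee'}\mathcal N=\frac1k\sum_{f\text{ out of }v}\mathcal N(f,e'). \tag{5}$$
The left side counts the routings in which $e'$ is reached from $e$ in at least one step and every circuit contains $e'$.

Fix the routing away from $v$. Both sides receive no contribution unless no circuit avoids $v$ and tracing backwards from $e'$ leads to $v$. In that case let $f_0$ be the out-edge through which $v$ is first reached.

Call an out-edge *terminal* if it is $f_0$, or if it leads to $\partial$ without returning to $v$. Let $j\ge1$ be the number of terminal edges. The allowed bijections at $v$ are those under which every in-edge eventually leads to a terminal edge. Choosing the predecessors of the nonterminal edges one at a time shows that there are
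$$(k-1)(k-2)\cdots j\cdot j!=j\,(k-1)!$$
of them.

By symmetry among the terminal edges, a given in-edge leads to $f_0$ in $(k-1)!$ of these. This is the contribution to the left side of (5). On the right, $f_0$ contributes $j(k-1)!$, each of the $k-j$ nonterminal edges contributes $(k-1)!$, and the other edges contribute nothing. The sum is $k!$. ∎

Write $X\sim Y$ if the ports $X,Y$ lie on the same strand, and $X\to Y$ if following that strand from $X$ leads to $Y$ (including $Y=X$). Let $\mathcal O$ be the set of open ports. Let $\mathcal F$ record the set of hubs, everything outside them, and the closed strands.

Apply Lemma 6 with edge set $\mathcal O$. The vertices are the hubs and the connections between consecutive ports outside hubs. All connections containing a pin are identified with $\partial$. Given $\mathcal F$, the routing is uniform among the circuit-free ones.

The walk $P$ follows strands and leaves each hub by a uniform open port. Its row and column sums are at most $1$, and its nonzero entries are bounded below. Put $G=(1-P)^{-1}$ on $\mathcal O$ and $G=0$ elsewhere. Then
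$$G(X,Y)=\mathbb P(X\in\mathcal O,\,X\to Y\mid\mathcal F)+G_1(X,Y),\qquad G_1\ge0,\quad\mathbb EG_1(X,Y)\le\mathbb P(X\sim Y,\,X\notin\mathcal O). \tag{6}$$
Indeed, $G_1$ counts routings with one circuit, which passes through $X$ and $Y$. Together with $\mathcal F$, these map injectively to configurations of twice the weight in which $X,Y$ share a closed strand.

The bounds on row and column sums also give
$$\mathcal E(w):=\tfrac12\sum P(X,Y)\big(w(X)-w(Y)\big)^2\le\langle w,(1-P)w\rangle. \tag{7}$$

### 3.3 The infinite-volume limit

Measure space in units of $2R$ and time in units of $2\tau$. Let $x_B\in\mathbb Z^D$ be the integer part of the lowest corner of the brick $B$. Give each port $X$ the position $x_X$ of the brick it enters. Put $\Lambda_n(z)=z+[-n,n]^D$ and $\Lambda_n=\Lambda_n(0)$.

Take $\beta\to\infty$ in $2\tau\mathbb N$, and then $L\to\infty$ and $h\downarrow0$ along sequences defining the Néel state. If $2R\nmid L$, lay bricks only in a maximal sub-box and place the origin uniformly at random among its cells.

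Along subsequences, the following variables converge jointly in law: the local combinatorial configuration, the hubs, the open labels, the colours, the relation $\sim$, and the entries of $P$ and $G$. Tightness follows from the Poisson moment bounds and $\mathbb EG(X,Y)\le1$. The limit is $\mathbb Z^D$-stationary and has no pins.

Sections 4 and 5 condition on hubs and strands in finite volume. Their estimates are meant for the iterated upper limit with all other parameters fixed, so they pass to the limit law.

Since $4\,\mathrm{Cov}$ of the $\sigma^1$ colours at $X,Y$ is $\mathbb P(X\sim Y)$, (2), (3) and stationarity give
$$\sum_{X,Y\in\Lambda_n}\mathbb P(X\sim Y)\le Cn^{D+2},\qquad\sum_{Y\in\Lambda_n}\mathbb P(X\sim Y)\le Cn^2\quad(X\in\Lambda_n). \tag{8}$$

## 4. The open strands are locally connected

Join two open ports by an edge if $P$ is positive in either direction. For $\gamma$ a strand or the empty set, put $\mathcal O_\gamma=\mathcal O\setminus\gamma$. Let $\mathcal U_n(z)$ be the event that the following hold.

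1. There is no pin in $\Lambda_{4n}(z)$. Every piece of strand between consecutive ports that meets $\Lambda_{3n}(z)$ has diameter at most $n$.
2. For every $\gamma$, the set $\mathcal O_\gamma\cap\Lambda_n(z)$ is nonempty and lies in one component of $\mathcal O_\gamma\cap\Lambda_{3n}(z)$.
3. Every piece of strand that crosses $\Lambda_n(z)\setminus\Lambda_{n/2}(z)$ passes there through a hub used by another open strand.

**Proposition 7.** *If $R$ is large enough, then $\mathbb P(\mathcal U_n(z)^c)\le Ce^{-n^c}$.*

*Proof.* **Step 1: bad regions are small.** Call a brick *$\gamma$-good* if it is sealed and each of its faces contains a port of $\mathcal O_\gamma$. Call a site of $\mathbb Z^D$ *$\gamma$-bad* if some brick within distance $2$ is not $\gamma$-good. Sites are adjacent if their sup-distance is $1$. In this step constants do not depend on $R$ until $R$ is fixed.

Let $K=3\cdot4^{d+1}$. Suppose that a $\gamma$-bad path crosses $\Lambda_{2K^j}(y)\setminus\Lambda_{K^j}(y)$, where $y\in K^j\mathbb Z^D$. It then makes two such crossings at level $j-1$, centred at distances $\frac43K^j$ and $\frac53K^j$ from $y$.

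Iterating gives a binary tree with $2^j$ bad sites as leaves. Two leaves whose last common ancestor has level $i$ are at least $K^i/4$ apart. For each leaf choose a nearby unsealed brick, or a nearby face missing $\mathcal O_\gamma$. There are at most $C^{2^j}$ possible outcomes, and $k=2^{j-1}$ of the leaves are of the same kind.

By the Poisson moment bounds, $k$ prescribed separated bricks are all unsealed with probability at most $(C\tau R^{d-1})^k=(C/R)^k$.

Now prescribe $k$ faces, and suppose that for some $\gamma$ they all miss $\mathcal O_\gamma$. Let $2R^dU$ be the number of open ports in them. These ports all lie on one strand. Conditionally on the strands, each of the events $M^3\le U$ and $|M^1|\ge U$ therefore has probability at least $\frac12$. Splitting according to whether $U\le km/2$, Lemma 3 bounds the probability by $6e^{-ck/\vartheta}$. Here
$$\vartheta\le C\sum_{i\ge0}\frac{2^i}{R+\tau K^i}\le CR^{-1/2}.$$

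Fix $R$ so large that $C^{2^j}\big[(C/R)^k+6e^{-ck\sqrt R}\big]\le e^{-2^j}$ for all $j\ge1$. Take $z=0$. Outside an event of probability $Ce^{-n^c}$, for every $\gamma$, all $\gamma$-bad clusters meeting $\Lambda_{4n}$ have diameter at most $s=n^{1/4}$. Since pins disappear as $h\downarrow0$, this gives property 1.

**Step 2: chains of good bricks.** The outer boundary of a finite connected set is connected [21]. Fill in the holes of the bad clusters. A path between the remaining sites can then be diverted around each cluster through good sites, moving by at most $s+1$.

Consider a shell $\Lambda_{r+10s}\setminus\Lambda_r$ with $n/2\le r\le2n$. It follows that any two curves crossing it pass through good bricks that are joined, inside the shell, by a chain of good bricks. Consecutive bricks of the chain share a face, and hence a port of $\mathcal O_\gamma$.

**Step 3: revealing the hubs.** Fix a configuration as above and fix $\gamma$, so that only the hub marks are random. Put $r_j=2n-j\sqrt n$. Let $\mathcal G_j$ be the graph on $\mathcal O_\gamma\cap\Lambda_{3n}$ with the edges along strands and the edges through hubs in $\Lambda_{2n}\setminus\Lambda_{r_j}$. Let $N_j$ count its components that meet $\Lambda_{r_j}$. Each of them leaves $\Lambda_{2n}$, because there are no pins.

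Suppose at least two components of $\mathcal G_j$ meet $\Lambda_{r_{j+1}}$, and let $\mathcal C$ be one of them. There are $cn^{1/4}$ disjoint shells between the radii $r_{j+1}$ and $r_j$. In each shell, follow a good chain from $\mathcal C$ to another component. The first brick with a port of $\mathcal O_\gamma\setminus\mathcal C$ also has a port of $\mathcal C$.

If any of these bricks is a hub, $\mathcal C$ merges with another component counted by $N_j$. Their marks have not yet been revealed. So, except with conditional probability $Cn^D(1-p_0)^{cn^{1/4}}$,
$$N_{j+1}\le\max(1,N_j/2).$$
After $C\log n$ steps we obtain property 2 for $\gamma$. At most $Cn^D$ choices of $\gamma$ matter.

Finally, each piece of a strand $\gamma$ as in property 3 passes through at least $cn^{1/4}$ $\gamma$-good bricks. There are at most $Cn^D$ minimal such pieces. A union bound finishes the proof. ∎

## 5. No single strand matters

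Let $V_\gamma$ be the number of ports of $\gamma$ in $\Lambda_\ell$.

**Proposition 8.** *For some $\delta>0$,*
$$\mathbb E\sum_\gamma V_\gamma^3\le C\ell^{D+4+1/4},\qquad\mathbb E\sum_{\gamma\text{ closed}}V_\gamma^2\le C\ell^{D+2-\delta}.$$

*Proof.* **Step 1: cutting out a piece.** Fix ports $X,Z\in\Lambda_\ell$ with $|x_X-x_Z|\ge\ell^{1/D}$, and let $\gamma$ be the strand of $X$. On the event $X\to Z$, condition on the set of hubs, everything outside them, the piece of $\gamma$ from $X$ to $Z$, and all closed strands other than $\gamma$.

Let $\mathcal O'$ be $\mathcal O\cup\gamma$ without the ports strictly between $X$ and $Z$. Let $X$ end at $\partial$, and let $Z$ start at $\partial$. The remaining possibilities are exactly the circuit-free routings of this graph. Their weight is $2$ if $\gamma$ closes up and $1$ otherwise.

Let $P'$ be the corresponding walk, $\mathcal E'$ its energy as in (7), and $u(Y)=(1-P')^{-1}(Z,Y)$. No circuit can contain $Z$. So, by Lemma 6,
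$$\tfrac12u(Y)\le\mathbb P(\text{the trail from }Z\text{ visits }Y\mid\text{conditioning})\le2u(Y). \tag{9}$$

For $t>0$, the row vector $(u\wedge t)(1-P')$ is nonnegative. Its total mass is the pairing of $u\wedge t$ with the killing probabilities. This is at most the same pairing for $u$, which is $1$. By (7),
$$\mathcal E'(u\wedge t)\le t. \tag{10}$$

**Step 2: a Sobolev inequality.** Fix a small $\epsilon>0$ and $M\ge4\ell$, and put $n(z)=\lceil(\ell+|z|)^\epsilon\rceil$. Constants in exponents will depend only on $D$. Assume that $\mathcal U_{n(z)}(z)$ and $\mathcal U_{2n(z)}(z)$ hold for all $z\in\Lambda_M$. This fails with probability at most $Ce^{-\ell^c}$, uniformly in $M$.

Choose $o(z)\in\mathcal O_\gamma\cap\Lambda_{n(z)}(z)$. For $v\ge0$ on $\mathcal O'$, put $\tilde v(z)=v(o(z))$. By property 2, the ports chosen for neighbouring sites are joined within distance $Cn(z)$.

Each $Y\in\mathcal O'\cap\Lambda_{2\ell}$ is likewise joined to $o(x_Y)$ within distance $C\ell^\epsilon$. For $Y\in\gamma$ this uses property 3. It applies because the remaining arc of $\gamma$ through $Y$ either ends at a pin or contains both $X$ and $Z$.

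Cauchy–Schwarz along these paths gives
$$\sum_{z\in\Lambda_M}(\ell+|z|)^{-C\epsilon}|\nabla\tilde v(z)|^2+\ell^{-C\epsilon}\sum_{Y\in\mathcal O'\cap\Lambda_{2\ell}}|v(Y)-\tilde v(x_Y)|^2\le C\mathcal E'(v).$$
The standard potential estimate on a box reads
$$|\tilde v(z)-\operatorname{avg}_{\Lambda_M}\tilde v|\le C\sum_{y\in\Lambda_M}(1+|y-z|)^{1-D}|\nabla\tilde v(y)| .$$
For $A\subset\mathcal O'\cap\Lambda_{2\ell}$, put $k_A(y)=\sum_{Y\in A}(1+|y-x_Y|)^{1-D}$. Since $D\ge3$,
$$\sum_yk_A(y)^2\le C\sum_{Y,Y'\in A}(1+|x_Y-x_{Y'}|)^{2-D}\le C|A|^{1+2/D}.$$
Also $k_A(y)\le C|A||y|^{1-D}$ for $|y|>4\ell$. So inserting the weight $(\ell+|y|)^{C\epsilon}$ changes this bound only by a factor $C\ell^{C\epsilon}$. Combining these estimates,
$$\sum_Av\le C\ell^{C\epsilon}|A|^{\frac12+\frac1D}\mathcal E'(v)^{\frac12}+C|A|\,M^{C\epsilon-D}\sum_{\Lambda_{2M}}v. \tag{11}$$

**Step 3: bounds on $u$.** By (8) and (9), $\mathbb E[1_{X\to Z}\sum_{\Lambda_{2M}}u]\le CM^2$. Since $D\geq 3$, we can choose $M=M(\ell)$ so that the last term of (11) is at most $|A|\ell^{-D}$ for all $v\le u$, outside an event of probability $e^{-\ell}$.

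Apply (10) and (11) to $v=u\wedge t$ and $A=\{u\ge t\}\cap\Lambda_{2\ell}$. This shows that the $k$th largest value of $u$ in $\Lambda_{2\ell}$ is at most $C\ell^{C\epsilon}k^{2/D-1}$. Hence
$$\sum_{Y\in\Lambda_\ell}u(Y)\le C\ell^{2+C\epsilon}.$$

Away from $Z$ we have $u=uP'$. If $u(X)>0$, the maximum principle gives a path from $Z$ to $X$ on which $u\ge u(X)$. By property 1 it contains at least $c\ell^{1/D-\epsilon}$ ports of $\Lambda_{2\ell}$. For small $\epsilon$ this gives $u(X)\le C\ell^{-\delta}$.

**Step 4: summation.** Insert these bounds in (9), and sum over $X,Z$ using (8). The expected number of triples met in the order $X,Z,Y$ is at most $C\ell^{D+4+C\epsilon}$. The expected number of pairs $X,Z$ on a common closed strand is at most $C\ell^{D+2-\delta}$.

The omitted pairs, with $|x_X-x_Z|<\ell^{1/D}$, add at most $C\ell^{D+3}$ and $C\ell^{D+1}$ respectively. Take $\epsilon$ and $\delta$ small. ∎

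## 6. Gaussianity

For $f\in C_c^\infty(\mathbb R^D)$ put
$$V_\gamma(f)=\ell^{-\frac{D+2}2}\sum_{X\in\gamma}f(x_X/\ell),\qquad\Sigma_\ell(f)=\sum_\gamma V_\gamma(f)^2,\qquad\psi_\ell(f)=\sum_\gamma\eta_\gamma V_\gamma(f),$$
where $\eta_\gamma=\pm1$ is the sign of the $\sigma^1$ colour of $\gamma$. Let $f^\sharp(y,s)=f(2Ry,2\tau s)$. By (2), (3) and Lemma 4, $\psi_\ell(f)$ is bounded in every $L^r$, and
$$\phi_\ell(f)-\tfrac\tau2\psi_\ell(f^\sharp)\to0\quad\text{in every }L^r. \tag{12}$$
By Jensen's inequality, $\Sigma_\ell(f)$ is also bounded in every $L^r$.

Since $\frac32(D+2)\ge D+4+\frac12$, Proposition 8 gives $\max_\gamma|V_\gamma(f)|\to0$ in probability. Hence $\mathbb E\sum_\gamma V_\gamma(f)^4\to0$. For $f\ge0$, Lemma 4 gives
$$3\,\mathbb E\Sigma_\ell^2-2\,\mathbb E\sum_\gamma V_\gamma(f)^4=\mathbb E\psi_\ell^4\le3(\mathbb E\Sigma_\ell)^2 .$$
So $\operatorname{Var}\Sigma_\ell(f)\to0$. By polarization this holds for every $f$. Therefore
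$$\mathbb Ee^{i\psi_\ell(f)}=\mathbb E\prod_\gamma\cos V_\gamma(f)=e^{-\mathbb E\Sigma_\ell(f)/2}+o(1). \tag{13}$$

It remains to identify the variance. Put
$$T_\ell(f)=\ell^{-D-2}\sum_{X,Y}f(x_X/\ell)\,G(X,Y)\,f(x_Y/\ell).$$
In finite volume, (6) and the second bound of Proposition 8 show that $2T_\ell-\mathbb E[\Sigma_\ell\mid\mathcal F]$ is $O(\ell^{-\delta})$ in $L^1$. By Fatou's lemma, in the limit law,
$$\mathbb E\,\big|2T_\ell(f)-\mathbb E\Sigma_\ell(f)\big|\to0. \tag{14}$$

## 7. Homogenization

We now work in the stationary limit law, with invariant $\sigma$-field $\mathcal I$. Let $r_z$ be the least integer such that $\mathcal U_n(z)$ holds for all $n\ge r_z$. It has all moments by Proposition 7. Thus the graph $\mathcal O$ is connected, $P$ is doubly stochastic, and $(1-P)G=1$ on $\mathcal O$.

Let $\nu_z$ be the number of open ports with position $z$. By Lemma 1, (3) and the colouring rule for $\sigma^3$, $\mathbb E[\nu_0\mid\mathcal I]$ equals the constant $\bar\nu=4m(2R)^d>0$.

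For a function $w$ on $\mathcal O$, put $dw(X,Y)=w(Y)-w(X)$ on edges and $dw=0$ on other pairs. Let $\tilde w(z)$ be the value of $w$ at the open port nearest to $z$, with ties broken covariantly. We write $\nabla$ for the forward lattice gradient and $\nabla^*$ for its adjoint.

A *local functional* is a translation-covariant sum $F_z(\Phi)=\sum_ec_z(e)\Phi(e)$ over pairs of ports, where $|c_z(e)|\le\zeta_z1\{e\subset\Lambda_{\zeta_z}(z)\}$ for some $\zeta_z$ with all moments. Then
$$\sum_e\|c_0(e)\|_6<\infty,\qquad\|F_0(\Phi)\|_{3/2}\le\sum_e\|c_0(e)\|_6\,\|\Phi(e)\|_2. \tag{15}$$
By property 2, $\nabla\tilde w(z)=\mathbf s_z(dw)$ for a local functional $\mathbf s$. The difference $w(X)-\tilde w(x_X)$ is also a local functional of $dw$.

**Lemma 9.** *There is a local functional $\mathbf j$ such that, for every $w$ and every finitely supported $\varphi$,*
$$\sum_{X\in\mathcal O}\varphi(x_X)\,(1-P)w(X)=\sum_z\nabla\varphi(z)\cdot\mathbf j_z(dw). \tag{16}$$

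*Proof.* For adjacent bricks $B,B'$, fix covariantly a shortest lattice path from $x_B$ to $x_{B'}$, reversed when $B,B'$ are exchanged. A step $X\to Y$ of the walk visits a sequence of bricks, ending with the one entered by $Y$. Concatenating paths gives a unit flow $I_{XY}$ from $x_X$ to $x_Y$.

The flow $J=\sum P(X,Y)I_{XY}$ is divergence-free. It is the sum of the fixed paths over all crossings between bricks by open strands. This holds at hubs as well, because there $I_{XY}$ depends only on $Y$.

We claim that, for deterministic finitely supported $\xi$,
$$\Big\|\sum_z\xi(z)J_i(z)\Big\|_r\le C_r\|\xi\|_{\ell^2}\qquad(r<\infty). \tag{17}$$
The sum is twice the conditional expectation, given the strands, of the analogous sum over all crossings weighted by their $\sigma^3$ colours. Links between bricks contribute terms $\int b_e\,dK_e$. A face $q$ at time $t$ contributes a multiple of
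$$\sum_{x\in q}(-1)^{x_1+\dots+x_d}\sigma^3_x(t).$$
Since $R$ is even, this is a sum of nearest-neighbour differences. So (17) follows from Lemma 2, (3) and Jensen's inequality.

Let $\Gamma$ be the Green function of $\nabla^*\!\cdot\nabla$ on $\mathbb Z^D$. Since $D\ge3$, $\nabla\Gamma\in\ell^2$. By (17),
$$\Psi_{ik}=\nabla_k\Gamma*J_i-\nabla_i\Gamma*J_k$$
is a stationary antisymmetric field with all moments. It satisfies $J_i=\sum_k\nabla_k^*\Psi_{ik}$.

The left side of (16) equals $\sum P(X,Y)(\varphi(x_Y)-\varphi(x_X))w(Y)$. This is
$$\sum_z\nabla\varphi(z)\cdot\Big[J(z)\tilde w(z)+\sum_{X,Y}P(X,Y)I_{XY}(z)\big(w(Y)-\tilde w(z)\big)\Big].$$
The second term in brackets is a local functional of $dw$. Summation by parts and antisymmetry turn the first contribution into
$$\sum_{z,i,k}\Psi_{ik}(z)\,\nabla_i\varphi(z+e_k)\,\nabla_k\tilde w(z),$$
which has the required form. ∎

Almost every ergodic component inherits these properties. Fix one. A *harmonic cocycle* is a stationary field $\Phi$ with $\sup_e\|\Phi(e)\|_2<\infty$, such that almost surely $\Phi=du$ for a function $u$ with $Pu=u$. The function $u$ need not be stationary.

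**Lemma 10.** *There is a matrix $A$, depending on the component, such that $\mathbb E\,\mathbf j_0(\Phi)=A\,\mathbb E\,\mathbf s_0(\Phi)$ for every harmonic cocycle $\Phi$.*

*Proof.* By linearity it suffices to show that $\mathbb E\,\mathbf s_0(\Phi)=0$ implies $\Phi=0$. Normalize $\tilde u(0)=0$.

By the ergodic theorem, $\tilde u(ne_i)/n$ converges in $L^1$. The limit is invariant under every shift, because a unit shift changes $\tilde u(ne_i)$ by two increments of bounded $L^1$ norm. It therefore equals its mean, which is $0$. So $\|\tilde u(z)\|_1=o(|z|)$.

Let $F$ be convex and $C^1$, equal to $s^2/2$ for $|s|\le\epsilon n$, with $|F'|\le\epsilon n$. Since $Pu=u$,
$$(P-1)F(u)(X)\ge\tfrac12\sum_YP(X,Y)\,\Phi(X,Y)^2\,1\{|u(X)|,|u(Y)|\le\epsilon n\}.$$
Apply (16) to $w=F(u)$, with $\varphi$ a nonnegative smooth bump at scale $n$. Since $|dF(u)|\le\epsilon n|\Phi|$, the right side of (16) is at most $C\epsilon n^D$ in $L^1$.

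Fix a pair $e$ and consider its translates in the support of $\varphi$. The probability that such a translate is an edge on which the indicator vanishes tends to $0$ uniformly. Dividing by $n^D$ gives $\mathbb E\Phi(e)^2\le C\epsilon$. Now let $\epsilon\downarrow0$. ∎

**Proposition 11.** *Let $f\in C_c^\infty(\mathbb R^D)$ have integral zero, and suppose $\mathbb E\Sigma_\ell(f)$ converges along a sequence $\ell\to\infty$. Then for almost every ergodic component the limit equals the absolutely convergent integral*
$$2\bar\nu^2\int\frac{|\hat f(p)|^2}{p\cdot Ap}\,\frac{dp}{(2\pi)^D}.$$

*Proof.* **Step 1: the limiting equation.** Put $w_\ell(X)=\ell^{-2}\sum_YG(X,Y)f(x_Y/\ell)$. By (6), (7), (8) and Fatou's lemma,
$$\mathbb E\,\mathcal E(w_\ell)\le C\ell^{D-2}. \tag{18}$$
For $y\in\mathbb R^D$, define $w_\ell^y$ in the same way from the function $f(\cdot+\lfloor\ell y\rfloor/\ell)$. Put $\Phi_\ell(y)=\ell\,dw^y_\ell$. By stationarity and (18), $\int\mathbb E\,\Phi_\ell(y)(e)^2\,dy\le C$ for every pair $e$. Pass to a subsequence along which all these variables converge weakly in $L^2(dy\otimes\mathbb P)$, and call the limit $\Phi$.

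For almost every $y$ and almost every component, $\Phi(y)$ is a harmonic cocycle, for the following reasons.

- Its sums around cycles vanish, because these linear constraints pass to weak limits.
- It is harmonic, because $\ell(1-P)w_\ell^y=O(1/\ell)$.
- It is stationary, because shifting $\Phi_\ell$ by $z$ amounts to changing $y$ by $z/\ell$.

Put $\bar{\mathbf s}(y)=\mathbb E[\mathbf s_0(\Phi(y))\mid\mathcal I]$, and define $\bar{\mathbf j}(y)$ similarly. By (15), these are the weak limits of
$$\mathbb E[\ell\nabla\tilde w_\ell(\lfloor\ell y\rfloor)\mid\mathcal I]\qquad\text{and}\qquad\mathbb E[\ell\,\mathbf j_{\lfloor\ell y\rfloor}(dw_\ell)\mid\mathcal I].$$
So $\bar{\mathbf s}$ is curl-free, and (16) gives $-\operatorname{div}\bar{\mathbf j}=\bar\nu f$. By (15) on each component, $\bar{\mathbf s}\in L^2(\mathbb R^D)$ almost surely. Lemma 10 gives $\bar{\mathbf j}=A\bar{\mathbf s}$.

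Write $f=-\operatorname{div}\mathbf f$ with $\mathbf f\in C_c^\infty$. The Fourier transform of $\bar{\mathbf s}$ has the form $ip\,W(p)$, with $(p\cdot Ap)W=\bar\nu\hat f$. Hence
$$\int\mathbf f\cdot\bar{\mathbf s}\,dy=\bar\nu\int\frac{|\hat f|^2}{p\cdot Ap}\,\frac{dp}{(2\pi)^D}. \tag{19}$$

**Step 2: comparison with $T_\ell$.** Take a box of side $C\ell$ containing the rescaled supports, with normalized counting measure. By (15) and (18), both $\nabla\tilde w_\ell$ and $w_\ell(X)-\tilde w_\ell(x_X)$ are $O(1/\ell)$ in $L^{3/2}$ of the box and the probability space.

By (6) and (8), the average of $1_{\mathcal O}|w_\ell|$ over the box has bounded expectation. The density of $\mathcal O$ tends to $\bar\nu>0$. Poincaré's inequality therefore shows that the $L^{3/2}$ norm of $\tilde w_\ell$ on the box is tight.

Average over blocks of a fixed side $k$, and let $\ell\to\infty$ and then $k\to\infty$. The ergodic theorem then lets us replace $\nu_z$ by $\bar\nu$:
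$$T_\ell(f)=\ell^{-D}\sum_z\nu_zf(z/\ell)\tilde w_\ell(z)+o(1)=\bar\nu\,\ell^{-D}\sum_z\mathbf f(z/\ell)\cdot\ell\nabla\tilde w_\ell(z)+o(1).$$
The errors tend to $0$ in probability.

The main term on the right is bounded in $L^{3/2}$. By (14) it converges in probability, and hence in $L^1$, to $\frac12\lim\mathbb E\Sigma_\ell(f)$. Its conditional expectation given $\mathcal I$ converges weakly to $\bar\nu$ times (19). ∎

## 8. Proof of the Theorem

Write $p=(k,\omega)$ and $g_\ell(p)=\ell^{-2}g(p/\ell)$, extended by zero outside the rescaled Brillouin zone. By (2), $|p|^2g_\ell$ is bounded. Let $|p|^2g_\infty$ be a weak-$*$ limit point in $L^\infty$. Along the corresponding subsequence,
$$\mathbb E\phi_\ell(f)^2\to\int|\hat f|^2g_\infty\,\frac{dp}{(2\pi)^D}.$$

Fix a nonzero $f$ of integral zero. Apply (12) and Proposition 11 to $f$ and to the countably many functions $f+f(\cdot+a)$, $a\in\mathbb Q^D$. This determines the Fourier transform of the even integrable function $|\hat f|^2g_\infty$.

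Since $\hat f\ne0$ almost everywhere, $1/g_\infty$ is a quadratic form. Up to a fixed change of units it is $p\cdot Ap$, for almost every ergodic component. The matrices $A$ do not depend on the subsequence, so the whole family $g_\ell$ converges.

The function $g$ is even in $\omega$ and invariant under signed permutations of $k$. Hence
$$g_\infty(k,\omega)=\frac{m^2}{\rho|k|^2+\chi\omega^2}$$
for some constants $\rho,\chi$. Passing to the limit in (2) gives (c). Part (a) follows from (12), (13) and the moment bounds.

For (b), let $F$ be a continuous compactly supported function of $k$, and let $t\ge0$. Since $F(k)/|p|^2$ is integrable,
$$\ell^{d-1}\!\int F(\ell k)e^{-t\ell E}\,d\mathcal S=\int F(k)e^{i\omega t}g_\ell\,\frac{dp}{(2\pi)^D}\ \longrightarrow\ \frac{m^2}{2\sqrt{\rho\chi}}\int\frac{F(k)\,e^{-tc_s|k|}}{|k|}\,\frac{dk}{(2\pi)^d}.$$
The continuity theorem for Laplace transforms gives (b). ∎
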